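\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\RSZ{{\mathcal R}}
\def\LL{{\mathcal L}}
\def\KK{{\mathcal K}}
\def\BB{{\mathcal B}}
\def\DD{{\mathcal D}}
\def\GG{{\mathcal G}}
\def\UU{{\mathcal U}}
\def\eps{\varepsilon}
\def\pa{\partial}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\arsinh}{arsinh}

\title[Shock formation for supercritical SQG at an insulating wall]{Shock formation for the supercritical SQG equation at an insulating wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the unforced SQG equation with dissipation of order $\alpha$ in a half-plane, bounded by an impermeable and insulating wall. We prove that the behavior of its solutions changes at $\alpha=1$. The problem is locally well posed for $2/3<\alpha\le 1$, and globally well posed for $\alpha=1$. For every $\alpha<1$ sufficiently close to $1$, an explicit class of smooth compactly supported data produces a jump discontinuity in finite time. The proof combines a monotonicity property of the nonlinearity near the Bahouri--Chemin cross with the enhancement of dissipation by the shear at the wall.
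\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Does anything happen to the dissipative surface quasi-geostrophic equation
\begin{align}
\pa_t\theta+u\cdot\nabla\theta+\nu\Lambda^\alpha\theta=0,\qquad u=\nabla^\perp\Lambda^{-1}\theta,\qquad \Lambda=(-\Delta)^{1/2},\label{eq:SQG}
\end{align}
when $\alpha$ drops below $1$? For the fractional Burgers equation the answer is known: solutions stay smooth if $\alpha\ge1$, and shocks form if $\alpha<1$ \cite{ADV,KNS}. For SQG only the first half of this picture has been available. Global regularity at $\alpha=1$ was proved in \cite{CaV,KNV}. Constantin and Vicol \cite{CoV} derived it from their nonlinear maximum principle, by showing that a solution with \emph{only small shocks} is smooth, and that large shocks cannot appear. They pointed out that it was not known whether the exponent $1$ marks an actual change in the dynamics.

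For $\alpha<1$ there are conditional and eventual regularity theorems \cite{CW,S}, and global regularity holds when $1-\alpha$ is small in terms of the datum \cite{CZV}. It also holds for logarithmically supercritical dissipation \cite{DKSV}. Continuity can be lost if the velocity is prescribed independently of $\theta$ \cite{SVZ}. Singularities have been found in related inviscid models. In the half-plane, the hyperbolic flow scenario of \cite{KS} leads to blow-up for modified SQG equations whose velocity is at least half a derivative smoother than that in \eqref{eq:SQG} \cite{KRYZ,GaP,Z,JKY}. For recent constructions without a boundary, see \cite{CDLM} for generalized SQG equations and \cite{Dai,Zh} for the porous medium equation.

In this paper we show that the change at $\alpha=1$ does occur for SQG in a half-plane with an impermeable, insulating wall. This means that the stream function is computed with the Dirichlet Laplacian, and the dissipation with the Neumann Laplacian. For $\alpha=1$ the solutions are regular for all time (Theorem~\ref{thm:regular}). For $\alpha_0<\alpha<1$ they are regular for a short time, after which a shock of size comparable to $\|\theta_0\|_{L^\infty}$ may form (Theorem~\ref{thm:shock}). To our knowledge this is the first proof of singularity formation for an unforced dissipative equation with the SQG velocity.

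The result has two limitations. First, the wall is essential. We do not settle the supercritical problem in the whole plane, nor for the Dirichlet dissipation of \cite{CI,CIN}. Second, the absolute constant $\alpha_0<1$ is close to $1$, and we make no claim about smaller exponents.

The singularity is modeled on the steady cross $\sgn x_1\sgn x_2$ of Bahouri and Chemin \cite{BC}. Its flow brings fluid to the origin along the wall, at a speed which does not decrease with the scale, and expels it along the vertical axis. Pointwise barriers as in \cite{KRYZ} are not directly available, since a bounded perturbation of arbitrarily small area can generate an unbounded velocity. We use instead an induction on scales, with two steps.

The first step shows that if the fluid arriving along the wall has an almost constant temperature, then any other fluid is flushed out of the corner. The reason is an exact inequality (Lemma~\ref{lem:images}): the direct self-interaction of the temperature deficit is antisymmetric, and its mirror images cancel at most one half of the velocity of the cross. Antisymmetry has long been used to confine vorticity \cite{MP}, and the sign of the images in a quadrant was exploited in \cite{ISG}.

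The second step shows that the temperature of the incoming fluid gets closer to a constant as the scale decreases. This is necessary. The dissipation pollutes the inflow at every scale, and a fixed amount of pollution, arranged in sharp fronts, could generate an arbitrarily large velocity. We exclude this using the shear at the wall, which together with the dissipation smooths the solution in the tangential direction. The normal velocity is a tangential Riesz transform, so it is then too small to matter. Here we use the hypoelliptic transfer of regularity known from kinetic theory \cite{B}, an interaction identity of the type used in \cite{GoP}, the method of Nash \cite{N}, and a doubling of variables in the spirit of \cite{IL}.

We write $c,C$ for positive constants which may change from line to line. In Section~\ref{sec:regular} they may depend on $\nu$, the datum and the exponents. From Section~\ref{sec:scales} on they depend only on $\alpha$. A constant is called \emph{absolute} if it does not depend on $\alpha$ either.

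\section{The SQG equation with an insulating wall}\label{sec:model}

In the half-plane $\{x_2>0\}$, the spectral powers of the Neumann and Dirichlet Laplacians are computed by even and odd reflection. We extend $\theta$ to $\RR^2$ as an even function of $x_2$, and put $\sigma=\sgn x_2$. The problem becomes
\begin{align}
\pa_t\theta+u\cdot\nabla\theta+\nu\Lambda^\alpha\theta=0,\qquad u=\RSZ^\perp(\sigma\theta),\qquad \theta(\cdot,0)=\theta_0,\label{eq:wall}
\end{align}
where $z^\perp=(-z_2,z_1)$ and
\[
\RSZ^\perp f(x)=\nabla^\perp\Lambda^{-1}f(x)=-\frac1{2\pi}\,P.V.\int_{\RR^2}\frac{(x-y)^\perp}{|x-y|^3}f(y)\,dy.
\]
Throughout the paper $2/3<\alpha\le1$, and $\theta_0\in C_c^\infty(\RR^2)$ is even in $x_2$.

Let $J_\eps$ be a radial mollifier, and let $\theta^\eps$ solve \eqref{eq:wall} with $u$ replaced by $u^\eps=J_\eps\RSZ^\perp(\sigma\theta^\eps)$. All derivatives of $u^\eps$ are controlled by $\|\theta^\eps\|_{L^2}$, so $\theta^\eps$ is smooth and global. Its $L^p$ norms do not increase, and it is bounded in $L^2_t\dot H^{\alpha/2}_x$. By the Aubin--Lions lemma, a subsequence converges to a global weak solution of \eqref{eq:wall}, strongly in $L^2_{loc}$ and weakly in $L^2$ at each time. We call any such limit a \emph{limit solution}. Multiplication by $\sigma$ is bounded on $H^{1/4}$, so by interpolation
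\begin{align}
u^\eps-\RSZ^\perp(\sigma\theta^\eps)\to0\quad\mbox{in } L^p(\RR^2\times[0,T]),\qquad 2\le p<\infty.\label{eq:error}
\end{align}

Where $\theta$ does not vanish on the wall, $u_1$ has a logarithmic singularity. The regularity class is chosen accordingly.

\begin{definition}[\bf Regular solution]
A weak solution $\theta\in L^\infty(0,T;L^2)$ is \emph{regular} on $[0,T]$ if $\theta\in L^\infty(0,T;C^\gamma)$ for all $\gamma<\alpha$, and $\pa_1\theta\in L^\infty(0,T;L^p)$ for all $2\le p<\infty$.
\end{definition}

\begin{theorem}[\bf Local well-posedness, and global well-posedness at $\alpha=1$]\label{thm:regular}
Let $2/3<\alpha\le1$ and $\nu>0$.
\begin{itemize}
\item[(a)] There is $T_0>0$ such that every limit solution is regular on $[0,T_0]$.
\item[(b)] A weak solution which lies in $L^\infty(0,T;L^2\cap C^\gamma)$ for some $\gamma>1-\alpha/2$ coincides on $[0,T]$ with every limit solution. In particular, regular solutions are unique.
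\item[(c)] If $\alpha=1$, the solution is regular on every interval $[0,T]$, and $\sup_{t\ge0}\|\theta(t)\|_{C^\gamma}<\infty$ for all $\gamma<1$.
\end{itemize}
\end{theorem}

Our main result is that (c) fails below the critical exponent.

\begin{theorem}[\bf Shock formation]\label{thm:shock}
There is an absolute constant $\alpha_0\in(2/3,1)$ with the following property. Let $\alpha_0<\alpha<1$, and let $\nu>0$ be sufficiently small in terms of $\alpha$. Let $\theta_0\in C_c^\infty(\{|x|\le2\nu^{-3}\})$ be odd in $x_1$ and even in $x_2$, with
\begin{align}
0\le\theta_0\le1\ \mbox{ for } x_1\ge0,\qquad \theta_0\ge1-\nu\ \mbox{ for } x_1\ge\nu,\ |x|\le\nu^{-3}.\label{eq:data}
\end{align}
Then, for each $T\in[1,2]$, every limit solution of \eqref{eq:wall} satisfies
\begin{align}
\theta(x,T)\sgn x_1\ge\tfrac12\qquad\mbox{for a.e. $x$ with } |x_2|\le|x_1|\le1.\label{eq:jump}
\end{align}
In particular, the regular solution with datum $\theta_0$ does not extend to $[0,1]$.
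\end{theorem}

The smallness of $\nu$ is a normalization. Indeed, $\nu^{-1}\theta(x,t/\nu)$ solves \eqref{eq:wall} with unit viscosity, so singularities form for any viscosity.

\section{Local and critical regularity}\label{sec:regular}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Let $\Delta_j$ denote the Littlewood--Paley projections, and let $\delta_hf=f(\cdot+h)-f$. If $v$ is divergence free, $0<s<1$ and $\gamma+s>1$, then
\begin{align}
\Big|\int f\,v\cdot\nabla\theta\Big|\le C\|\theta\|_{C^\gamma}\|v\|_{L^p}\Big(\|f\|_{L^{p'}}+\sup_h|h|^{-s}\|\delta_hf\|_{L^{p'}}\Big).\label{eq:trilinear}
\end{align}
To see this, let $f_j=J_{2^{-j}}f$ and write the contribution of $\Delta_j\theta$, $j\ge0$, as
\[
\int(f-f_j)\,v\cdot\nabla\Delta_j\theta-\int\Delta_j\theta\,v\cdot\nabla f_j.
\]
Both terms carry the summable factor $2^{j(1-\gamma-s)}$. The low frequencies are bounded by H\"older's inequality.

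We derive two estimates for $\theta=\theta^\eps$, uniformly in $\eps$. The function $w=\pa_1\theta$ obeys
\[
(\pa_t+u\cdot\nabla+\nu\Lambda^\alpha)w=-\pa_1u\cdot\nabla\theta.
\]
Since $\pa_1$ commutes with $\sigma$ and $\pa_2u_2=-\pa_1u_1$, we have
\begin{align}
\|\pa_1u\|_{L^p}+\|\nabla u_2\|_{L^p}\le C\|w\|_{L^p}.\label{eq:u2}
\end{align}
Let $p\ge2$, $f=|w|^{p-2}w$, $G=|w|^{p/2}\sgn w$ and $D=\|G\|_{\dot H^{\alpha/2}}^2$. The Stroock--Varopoulos inequality gives $\int f\Lambda^\alpha w\ge cD$. Also,
\[
\|\delta_hf\|_{L^{p'}}\le C\|\delta_hG\|_{L^2}\|w\|_{L^p}^{p/2-1}\le C|h|^{\alpha/2}D^{1/2}\|w\|_{L^p}^{p/2-1}.
\]
Thus \eqref{eq:trilinear} with $s=\alpha/2$ yields, for $\gamma>1-\alpha/2$,
\begin{align}
\frac d{dt}\|w\|_{L^p}^p+cD\le C(1+\|\theta\|_{C^\gamma}^2)\|w\|_{L^p}^p.\label{eq:tangential}
\end{align}

For the second estimate we write
\[
(\pa_t+u_2\pa_2+\nu\Lambda^\alpha)\Delta_j\theta=-\Delta_j(u_1w)+\big(u_2\pa_2\Delta_j\theta-\pa_2\Delta_j(u_2\theta)\big)+\Delta_j(\theta\,\pa_2u_2).
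\]
Let $p>4/\alpha$. By \eqref{eq:u2} and the Bernstein and Morrey inequalities, the right side is at most $C2^{4j/p}\|w\|_{L^p}$ in absolute value. At a point where $|\Delta_j\theta|$ is maximal we have
\[
\sgn(\Delta_j\theta)\,\Lambda^\alpha\Delta_j\theta\ge c2^{j\alpha}\|\Delta_j\theta\|_{L^\infty}.
\]
This is the frequency localized maximum principle of \cite{WZ}. Consequently,
\begin{align}
\|\theta(t)\|_{C^{\alpha-4/p}}\le CW_p(t),\qquad W_p(t)=1+\sup_{t'\le t}\|w(t')\|_{L^p}.\label{eq:normal}
\end{align}

(a) Since $\alpha>2/3$, we may fix $p$ with $\alpha-4/p>1-\alpha/2$. Then \eqref{eq:tangential} and \eqref{eq:normal} give $W_p(t)\le W_p(0)+C\int_0^tW_p^3$, so $W_p$ is bounded on some interval $[0,T_0]$. On that interval \eqref{eq:tangential} bounds all the other norms $\|w\|_{L^q}$, $2\le q<\infty$, and \eqref{eq:normal} bounds the H\"older norms.

(b) Let now $\theta$ be the given weak solution. The difference $d=\theta^\eps-\theta$ solves a linear equation with the smooth drift $u^\eps$ and the force $-(u^\eps-u)\cdot\nabla\theta$. By \eqref{eq:trilinear}, the $H^{-\alpha/2}$ norm of this force is at most
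\[
C\|u^\eps-u\|_{L^2}\le C\|d\|_{L^2}+C\|J_\eps u-u\|_{L^2}.
\]
The energy estimate and Gr\"onwall's inequality give $d\to0$ in $L^\infty(0,T;L^2)$.

(c) We use the theorem of Caffarelli and Vasseur \cite{CaV}: for $\alpha=1$, a smooth solution of a drift-diffusion equation with divergence-free drift obeys a H\"older estimate at times $t\ge T_0$, which depends only on $T_0$, $\nu$, the $L^2\cap L^\infty$ norm of the datum, and the $L^\infty_t(L^2\cap BMO)$ norm of the drift. With (a), this gives $\sup_t\|\theta^\eps\|_{C^{\gamma_1}}\le C$ for some $\gamma_1\in(0,1/2)$. Interpolating with \eqref{eq:normal}, we get
\[
\|\theta^\eps\|_{C^\gamma}^2\le CW_p^{b},\qquad b=\frac{2(\gamma-\gamma_1)}{1-4/p-\gamma_1}<1,
\]
provided that $\gamma>1/2$ is close to $1/2$ and $p$ is large. Next, $\|\delta_hw\|_{L^p}^p\le C\|\delta_hG\|_{L^2}^2\le C|h|D$. Hence, for every $\ell>0$,
\[
\|w\|_{L^p}\le\|w-J_\ell w\|_{L^p}+\|\pa_1J_\ell\theta^\eps\|_{L^p}\le C(\ell D)^{1/p}+C\ell^{-1}.
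\]
Choosing $\ell$ to be a large multiple of $\|w\|_{L^p}^{-1}$ gives $D\ge c\|w\|_{L^p}^{p+1}$, an integrated form of the nonlinear lower bound of \cite{CoV}. Therefore
\[
\frac d{dt}\|w\|_{L^p}^p\le\big(CW_p^b-c\|w\|_{L^p}\big)\|w\|_{L^p}^p,
\]
and $W_p$ is bounded on $[0,\infty)$ for every large $p$. We conclude as in (a).
\end{proof}

\section{The induction on scales}\label{sec:scales}

From now on $\theta_0$ is as in Theorem~\ref{thm:shock}, and $T\in[1,2]$ is fixed. We set
\[
K=4000,\qquad \alpha_0=1-\frac\kappa{100},\qquad \nu_r=\nu r^{1-\alpha},
\]
where $\kappa\in(0,1/100)$ is an absolute constant chosen in Section~\ref{sec:inflow}. The number $\nu_r$ is the effective viscosity at scale $r$.

We work with the smooth functions $\theta^\eps,u^\eps$ and drop the superscript. Every statement about a given scale is meant for all $\eps$ which are small enough in terms of that scale. We write $o(1)$ for terms which vanish as $\eps\to0$ because of \eqref{eq:error}. The symmetries of $\theta_0$ are preserved, and the maximum principle for odd functions gives
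\begin{align}
0\le\theta\le1\qquad\mbox{for }x_1\ge0.\label{eq:sign}
\end{align}

\begin{definition}[\bf Clean scales and quiet inflow]\label{def:clean}
A dyadic number $r$ is a \emph{clean scale} if there is a constant $a_r$ such that, for all $t\ge0$ in $[T-Kr,T]$,
\begin{align}
&|\theta(x,t)-a_r|\le\nu_r^{1-\kappa}\qquad\mbox{for } r\le x_1\le2r,\ |x_2|\le x_1,\label{eq:clean1}\\
&\int_{[0,r]^2}|\theta(x,t)-a_r|\,dx\le\nu_r^{2/5}r^2.\label{eq:clean2}
\end{align}
We require $a_r=1$ if $r\ge\nu^{-1}$. The \emph{inflow at scale $\rho$ is quiet} if there is a constant $a$ such that, for all $t\ge0$ in $[T-2K\rho,T]$,
\begin{align}
|\theta(x,t)-a|\le\tfrac14\nu_\rho^{1-\kappa}\qquad\mbox{for }100\rho\le x_1\le102\rho,\ |x_2|\le51\rho.\label{eq:quiet}
\end{align}
We require $a=1$ if $\rho\ge1/(2K)$.
\end{definition}

In the next two theorems, $\rho<\nu^{-1}$ is dyadic and all dyadic scales in $[2\rho,4\nu^{-2}]$ are assumed to be clean. The smallness required of $\nu$ does not depend on $\rho$.

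\begin{theorem}[\bf From quiet inflow to a clean scale]\label{thm:step1}
If the inflow at scale $\rho$ is quiet, then $\rho$ is a clean scale.
\end{theorem}

\begin{theorem}[\bf Persistence of quiet inflow]\label{thm:step2}
The inflow at scale $\rho$ is quiet.
\end{theorem}

We first collect the tools common to both proofs, and deduce Theorem~\ref{thm:shock}.

\subsection*{Rescaling and trajectories}
Given $L\le\nu^{-1}$, to \emph{rescale by $L$} means to replace $\theta$ by $\theta(Lx,T+Lt)$. The new function solves the same problem for $-T/L\le t\le0$, with viscosity $\mu=\nu_L$. We always write
\[
M=\log(1/\mu),\qquad\zeta=\mu^\kappa,\qquad s=-t.
\]
Since $\mu\le\nu^{1/2}$, we may assume that $\mu$ is as small as we like.

The exponent $p=M$ is convenient because $(\mu^{-C})^{1/M}=e^C$. Both $\nu^{-1}$ and $L^{-1}$ are at most $\mu^{-C}$, so $\|\theta(t)\|_{L^M}\le C$. The norm of $\RSZ^\perp$ on $L^p$ is $O(p)$ for $p\ge2$, and hence
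\begin{align}
\|u(t)\|_{L^M}\le CM.\label{eq:crudeu}
\end{align}

The backward trajectory issued from $x$ at time $-s_0$ is the solution of
\[
X_s=x-\int_{s_0}^su(X_{s'},-s')\,ds'+W_s,\qquad s_0\le s\le T/L,
\]
where $W$ is the stable process with generator $-\mu\Lambda^\alpha$ and $W_{s_0}=0$. By It\^o's formula, $\theta(x,-s_0)=\EE\,\theta(X_s,-s)$. We use the standard bound
\begin{align}
\PP\Big(\sup_{s\le s_0+S}|W_s|>R\Big)\le C\mu SR^{-\alpha}.\label{eq:noise}
\end{align}
Since $u$ is divergence free, it does not enter the energy estimate, and Nash's argument \cite{N} shows that
\begin{align}
\mbox{the density of $X_s$ is at most } C(\mu(s-s_0))^{-2/\alpha}.\label{eq:nash}
\end{align}
Suppose that $\|g(\cdot,t)\|_{L^M}\le G$ for all $t$, and that $S\ge\mu^3$. By \eqref{eq:nash} and Minkowski's inequality, the integral of $|g|$ along the trajectory over $[s_0,s_0+S]$ has norm at most $CGS$ in $L^M(\PP)$. Chebyshev's inequality then gives, with a larger $C$,
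\begin{align}
\PP\Big(\int_{s_0}^{s_0+S}|g(X_s,-s)|\,ds>CGS\Big)\le\mu^2.\label{eq:occupation}
\end{align}
Here the integral is stopped at the initial time if necessary. In the same way, the integral of the error \eqref{eq:error} along a trajectory has expectation $o(1)$, uniformly in the starting point.

Take in particular $L=1$. With probability at least $1-C\nu$, a trajectory moves by at most $CM$ before it reaches the initial time. In the original variables, \eqref{eq:data} thus gives
\begin{align}
1-C\nu\le\theta(x,t)\le1\qquad\mbox{for } x_1\ge\nu^{-\kappa},\ |x|\le\tfrac12\nu^{-3},\ 0\le t\le T.\label{eq:base}
\end{align}

\subsection*{The larger scales}
The regions in \eqref{eq:clean1} for $r$ and $2r$ intersect. Summing a geometric series over consecutive clean scales, we find
\begin{align}
|a_r-a_{r'}|\le C\nu_{r'}^{1-\kappa}\quad(r\le r'),\qquad |a_r-1|\le\nu^{1/2}.\label{eq:levels}
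\end{align}
Assume that the dyadic scales in $[2\rho,4\nu^{-2}]$ are clean, and let $|a-a_{2\rho}|\le C\nu_\rho^{1-\kappa}$. Rescale by some $L\le\nu^{-1}$ for which $\varrho=\rho/L$ lies in $[\mu^3,\mu^{-2\kappa}]$. Note that $L/\mu\le\nu^{-2}$ and $\nu_{L/\mu}=\mu^\alpha$. It follows from \eqref{eq:clean1}, \eqref{eq:clean2} and \eqref{eq:levels} that
\begin{align}
&|\theta-a|\le\delta:=\mu\zeta^{-9/8}\qquad\mbox{on }\KK=\{2\varrho\le x_1\le\mu^{-1},\ |x_2|\le x_1,\ s\le Kx_1/2\},\label{eq:cone}\\
&\int_{|x|\le r}|\theta-a\sgn x_1|\,dx\le\mu^{1/3}r^2\qquad\mbox{for }2\varrho\le r\le2\mu^{-1},\ s\le Kr.\label{eq:mass}
\end{align}

The velocity of the cross, with the principal value taken also at infinity, is
\[
\bar u=\RSZ^\perp(\sgn x_1\sgn x_2)=\frac2\pi\Big(-\arsinh\frac{x_1}{|x_2|},\ \arsinh\frac{x_2}{|x_1|}\Big).
\]
We have
\begin{align}
u=a\bar u+\RSZ^\perp\big(\sigma(\theta-a\sgn x_1)\big)+o(1).\label{eq:split}
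\end{align}
The function $\sigma(\theta-a\sgn x_1)$ is bounded, and even under $x\mapsto-x$. Its restriction to $\{|x|\ge2\mu^{-1}\}$ therefore generates in $\{|x|\le\mu^{-1}\}$ a velocity of size $O(\mu|x|)$, with gradient $O(\mu)$. The remaining $O(M)$ dyadic shells are estimated by \eqref{eq:mass}.

\begin{proof}[Proof of Theorem~\ref{thm:shock}]
By \eqref{eq:base} and \eqref{eq:sign}, the dyadic scales in $[\nu^{-1},4\nu^{-2}]$ are clean, with $a_r=1$. By Theorems~\ref{thm:step1} and \ref{thm:step2}, each smaller dyadic scale $r$ is clean once $\eps$ is small enough. By \eqref{eq:levels}, we then have $\theta^\eps(\cdot,T)\ge1/2$ on $\{r\le x_1\le2r,\ |x_2|\le x_1\}$. This bound passes to the weak limit at time $T$. Since $r$ is arbitrary and $\theta$ is odd in $x_1$, we obtain \eqref{eq:jump}. The last assertion follows from Theorem~\ref{thm:regular}(b).
\end{proof}

\section{Flushing the corner}\label{sec:flush}

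Let $Q=(0,\infty)^2$. For a function $F$ on $Q$, let $\UU_\ell F$ be the velocity generated by the extension of $F$ which is odd in both variables, when the factor $|x-y|^{-3}$ in the kernel of $\RSZ^\perp$ is replaced by $k(|x-y|)$, where
\[
k(r)=(r^{-3}-\ell^{-3})_+.
\]
The operator $\UU_\ell$ has range $\ell$. It is bounded on $L^q(Q)$ for $1<q<\infty$, uniformly in $\ell$.

\begin{lemma}[\bf The images cancel at most half of the flow]\label{lem:images}
We have
\[
\UU_\ell F=(-A_1F-B_1F,\ A_2F+B_2F),
\]
where the kernels of the $A_i$ are antisymmetric and bounded by $|x-y|^{-2}{\bf 1}_{|x-y|\le\ell}$. If $0\le F\le a$, then $0\le B_iF\le\frac a2|\bar u_i|$ in $Q$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:images}]
By symmetry it suffices to treat $i=2$. With $\bar y=(y_1,-y_2)$ and $\tilde y=-\bar y$, the kernels are
\[
A_2=-\frac{x_1-y_1}{2\pi}\big(k(|x-y|)-k(|x-\bar y|)\big),\qquad B_2=\frac{x_1+y_1}{2\pi}\big(k(|x-\tilde y|)-k(|x+y|)\big).
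\]
In $Q$ we have $|x-y|\le|x-\bar y|$ and $|x-\tilde y|\le|x+y|$. The claims about $A_2$ follow. Both $k(r)$ and $r^{-3}-k(r)$ are non-increasing, so
\[
0\le B_2(x,y)\le\frac{x_1+y_1}{2\pi}\Big(\frac1{|x-\tilde y|^3}-\frac1{|x+y|^3}\Big)=-\frac1{2\pi}\pa_{y_1}\Big(\frac1{|x-\tilde y|}-\frac1{|x+y|}\Big).
\]
The integral of the right side over $y\in Q$ is
\[
\frac1{2\pi}\int_{-x_2}^{x_2}\frac{dz}{\sqrt{x_1^2+z^2}}=\frac12\bar u_2(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step1}]
Let $a$ be the constant in \eqref{eq:quiet}. The region in \eqref{eq:quiet} is contained in the region in \eqref{eq:clean1} for $r=64\rho$, so $|a-a_{2\rho}|\le C\nu_\rho^{1-\kappa}$. We rescale by $L=\rho$, and work on $[t_1,0]$, where $t_1=\max\{-2K,-T/\rho\}$.

\emph{The functional.} Let $\omega>0$ be a small absolute constant. By \eqref{eq:sign} and \eqref{eq:levels}, the deficit $w=a-\theta$ satisfies $-\omega\le w\le a$ for $x_1>0$. Let $\Gamma$ be the convex function which equals $0$ for $z\le0$, $z^2/(2\omega)$ for $0\le z\le\omega$, and $z-\omega/2$ for $z\ge\omega$. Put
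\[
F=\Gamma(|w|-\vartheta(t)),\qquad\vartheta(t)=\tfrac14\mu^{1-\kappa}+\mu M^3(t-t_1)\le\tfrac12\mu^{1-\kappa},\qquad\ell=M^{-2}.
\]
With $g=\sgn(w)(|w|-\vartheta)_+-F$, we have
\begin{align}
w=F+g+b,\qquad0\le F\le a,\qquad g^2\le5\omega F,\qquad|b|\le\vartheta.\label{eq:three}
\end{align}
The bound on $g$ uses $w\ge-\omega$.

Let $\lambda$ be either $M/10$ or $10M$, and define
\[
\phi=6\log(1+x_1)-|x_2|,\qquad\Phi=e^{\lambda\phi},\qquad I(t)=\int_QF\chi\Phi\,dx.\]
Here $\chi$ is a fixed cut-off, even in $x_2$, which equals $1$ for $x_1\le100.5$, $|x_2|\le49$, and vanishes unless $x_1<101$, $|x_2|<50$. Let $R=(0,102)\times(0,51)$. By \eqref{eq:quiet}, $F=0$ in $R\cap\{x_1\ge100\}$. In $R\cap\{x_2\ge48\}$ we have $\Phi\le e^{-20\lambda}\le\mu^2$. Therefore
\begin{align}
\int_RF\Phi\le I+C\mu^2,\qquad\int_QF\Phi|u\cdot\nabla\chi|\le C\mu.\label{eq:edges}
\end{align}
Since $\lambda\ell\le1$, the weight $\Phi$ changes by at most an absolute factor over a distance $\ell$.

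\emph{The dissipation.} The function $F$ is convex in $\theta$. We use this for the jumps of length at most $\ell$ which stay in $\{x_1>0\}$, and use $|\theta|\le1$ for the others. For $x_1>0$ this gives
\[
(\pa_t+u\cdot\nabla)F\le\mu c_\alpha\int_{|y-x|\le\ell,\ y_1>0}\frac{F(y)-F(x)}{|x-y|^{2+\alpha}}\,dy+\Gamma'\cdot\big(C\mu\ell^{-\alpha}+C\mu x_1^{-\alpha}{\bf 1}_{x_1<\ell}-\vartheta'\big),
\]
where $c_\alpha$ is the normalizing constant of $\Lambda^\alpha$. We have $0\le\Gamma'\le1$ and $\vartheta'\ge C\mu\ell^{-\alpha}$. Moreover, $\Phi\le C$ for $x_1<\ell$, and $x_1^{-\alpha}$ is integrable. We integrate against $\chi\Phi$ and move the symmetric nonlocal operator onto this Lipschitz weight. The velocity is tangent to both axes, so \eqref{eq:edges} yields
\begin{align}
I'\le\lambda\int_QF\chi\Phi\,u\cdot\nabla\phi+C\mu\lambda I+C\mu.\label{eq:I}
\end{align}

\emph{The transport.} The part of the kernel omitted from $\UU_\ell$ is bounded by $\min\{\ell^{-2},|x-y|^{-2}\}$. By \eqref{eq:mass} and \eqref{eq:split}, we have in $R$
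\[
u=a\bar u-\UU_\ell F-\UU_\ell g-\UU_\ell b+O(\mu^{1/4})+o(1).
\]
In $Q$, on the support of $\chi$, we have $\pa_1\phi\ge1/17$ and $\pa_2\phi=-1$. By Lemma~\ref{lem:images}, the terms $a\bar u$ and $B_iF$ together contribute to $u\cdot\nabla\phi$ at most
\[
-\frac a2\Big(\frac{|\bar u_1|}{17}+|\bar u_2|\Big)\le-\frac{a\arsinh1}{17\pi}\le-\frac1{70}.
\]
For the terms $A_iF$, put $\Psi=\chi\Phi\pa_i\phi$. By antisymmetry,
\[
\Big|\int\Psi FA_iF\Big|=\frac12\Big|\iint A_i(x,y)(\Psi(x)-\Psi(y))F(x)F(y)\,dx\,dy\Big|\le C\lambda\ell\int_RF\Phi.
\]
Applying the $L^2$ bound for $\UU_\ell$ on squares of side $\ell$, and using \eqref{eq:three}, we get
\[
\int F\chi\Phi|\UU_\ell g|\le C_0\Big(\int_RF^2\Phi\Big)^{1/2}\Big(\int_Rg^2\Phi\Big)^{1/2}\le4C_0\sqrt\omega\int_RF\Phi,
\]
with $C_0$ absolute. Finally, $\|\UU_\ell b\|_{L^q(R)}\le C_q\mu^{1/2}$. We take $q=2000$, and note that $\Phi\le e^{28\lambda}\le\mu^{-280}$ in $R$. Splitting according to whether $|\UU_\ell b|$ exceeds $\mu^{1/4}$, we find
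\[
\int F\chi\Phi|\UU_\ell b|\le\mu^{1/4}I+C\mu^2.
\]
We now fix $\omega$ small. Then \eqref{eq:I} becomes
\[
I'\le-\frac\lambda{100}I+C\mu+o(1),
\]
where the last term tends to zero in $L^1(dt)$.

\emph{Conclusion.} If $t_1=-2K$, then $I(t_1)\le Ce^{28\lambda}$, and our choice of $K$ gives $I(t)\le C\mu$ for $t\ge-K-1$. Otherwise $\rho\ge1/(2K)$ and $a=1$. In this case $F(\cdot,t_1)$ vanishes in $R\cap\{x_1\ge\nu/\rho\}$ by \eqref{eq:data}. Hence $I(t_1)\le C\mu$, and $I(t)\le C\mu$ on all of $[t_1,0]$.

Note that $|w|\le\vartheta+C\sqrt F$. On $[0,1]^2$ we have $\phi\ge-1$, so the choice $\lambda=M/10$ gives
\[
\int_{[0,1]^2}|w|\le\vartheta+C\mu^{9/20}\le\mu^{2/5}.
\]
This is \eqref{eq:clean2} with $a_\rho=a$.

On $S=\{1/2\le x_1\le3,\ |x_2|\le x_1+1/2\}$ we have $\phi\ge1$, so the choice $\lambda=10M$ gives $\int_SF\le\mu^{10}$. Start a backward trajectory at a point with $1\le x_1\le2$, $|x_2|\le x_1$, $t\ge-K$, and follow it for a time $M^{-2}$. By \eqref{eq:crudeu}, \eqref{eq:noise} and \eqref{eq:occupation}, it stays in $S$ with probability at least $1-C\mu$. By \eqref{eq:nash},
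\[
|\theta(x,t)-a|\le C\mu+\tfrac12\mu^{1-\kappa}+C\big((\mu M^{-2})^{-2/\alpha}\mu^{10}\big)^{1/2}\le\mu^{1-\kappa}.
\]
If the trajectory reaches the initial time sooner, then $a=1$ and we use \eqref{eq:data} instead. This proves \eqref{eq:clean1}.
\end{proof}

\section{Decay of oscillation along the wall}\label{sec:inflow}

In this section we prove Theorem~\ref{thm:step2}. For $\rho\ge\nu^{-\kappa}$ it follows from \eqref{eq:base}. For smaller $\rho$ we rescale by
\[
L=\min\{1/2,\ \rho\nu_\rho^{-2}\}.
\]
Then $\varrho=\rho/L\in[\mu^3,\mu^{-2\kappa}]$, and \eqref{eq:cone}--\eqref{eq:split} hold with $a=a_{2\rho}$. Since $\nu_\rho\ge\mu^{1+3(1-\alpha)}$, it suffices to prove \eqref{eq:quiet}, for some new constant, with the right side $C\mu\zeta^{-1/8}$. All trajectories in this section start in the rescaled window
\begin{align}
0\le s_0\le2K\varrho,\qquad100\varrho\le x_1\le102\varrho,\qquad|x_2|\le51\varrho.\label{eq:window}
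\end{align}

\subsection*{The trajectories stay near the wall}
Let $v=(\theta-a){\bf 1}_\KK$ and
\[
\KK'=\{50\varrho\le x_1\le\mu^{-1/2},\ |x_2|\le\tfrac34x_1,\ s\le Kx_1/4\}.
\]
The ball of radius $x_1/10$ around a point of $\KK'$ lies in $\KK$. Hence \eqref{eq:mass} and \eqref{eq:split} give, in $\KK'$,
\begin{align}
u=a\bar u+u^{f}+\RSZ^\perp(\sigma v)+o(1),\qquad|u^f|+x_1|\nabla u^f|\le\mu^{1/4},\qquad|u_2^f|\le\mu^{1/4}\frac{|x_2|}{x_1}.\label{eq:velocity}
\end{align}
The last bound holds because $u_2^f$ is odd in $x_2$. By \eqref{eq:cone}, $\|\RSZ^\perp(\sigma v)\|_{L^M(\RR^2)}\le CM\delta$ at each time.

Write $X_s=(X^1_s,X^2_s)$ and $s'=s-s_0$. Let $E_0$ be the event that the following hold for all $s\le\min\{4,T/L\}$:
\begin{itemize}
\item $|W_s|\le(s'+\varrho)/200$;
\item the integral of $|u|$ along the trajectory up to time $s$ is at most $CM(s'+\varrho)$;
\item the corresponding integral of the absolute values of the last two terms of $u$ in \eqref{eq:velocity} is at most $CM\delta(s'+\varrho)$.
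\end{itemize}
We apply \eqref{eq:noise} and \eqref{eq:occupation} for dyadic values of $s'+\varrho$ and sum. Since $\alpha<1$, this gives $\PP(E_0)\ge1-C\mu$.

In $\KK'$ we have $-a\bar u_1-u_1^f\ge0.6$, while $a\bar u_2+u_2^f$ has the sign of $x_2$. Backward in time, this part of the drift pushes the trajectory to the right and toward the wall. The remaining displacement is at most $(s'+\varrho)/100$ on $E_0$. Up to and including the first exit time from $\KK'$, we thus have
\begin{align}
99\varrho+\frac{s'}2\le X^1_s\le CM(s'+\varrho),\qquad|X^2_s|\le51\varrho+2\sup_{[s_0,s]}|W|+CM\delta(s'+\varrho).\label{eq:path}
\end{align}
For the second bound, one integrates from the last time at which $X^2$ changed sign. These inequalities place the trajectory in the interior of $\KK'$, so on $E_0$ it never exits.

If $L=1/2$, the initial time is reached at $s=2T\le4$. On $E_0$ the trajectory is then in the set where $\theta_0\ge1-\nu$. Thus $|\theta-1|\le C\mu$ in the window \eqref{eq:window}, and the theorem is proved in this case. This covers all $\rho\ge1/(2K)$.

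Assume from now on that $L<1/2$. Then $\varrho\le\mu^2$, and the solution is defined for $s\le2$. We introduce the boundary layer variables
\[
\xi=\frac{x_1}M,\qquad y=\frac{x_2}h,\qquad\mbox{where }h=\mu^{1/\alpha},\qquad\mbox{and put }Y=\zeta^{-2}.
\]
Positions, densities and norms refer to these variables from here on, and space-time norms use $ds\,d\xi\,dy$. The choice of $\alpha_0$ ensures that
\begin{align}
CM\delta/h\le\zeta^{-3/2}.\label{eq:ratio}
\end{align}

By a \emph{power of $\zeta$} we mean $\zeta^q$ with an absolute exponent $q$ that does not depend on $\kappa$. We shall select finitely many of them, and then take $\kappa$ so small that they all lie in $[\mu^{1/200},\mu^{-1/200}]$.

Let $\tau\le1/2$ be either $1/2$ or a power of $\zeta$. Let $E_1\subset E_0$ be the event that, in addition, $|W_s|\le hY/10$ for $s\le1$, and $|W_s|\le\tau hY/10$ for $s\le\tau$. By \eqref{eq:noise}, $\PP(E_1)\ge1-\zeta$. On $E_1$, the bounds \eqref{eq:path} and \eqref{eq:ratio} give $|y|\le Y$ for $s\le1$, and $|y|\le\tau Y$ for $s\le\tau$. For $\mu^{1/2}\le s\le1$ we then have $x_1/|x_2|\ge\mu^{-1/3}$ along the trajectory, and so $-a\bar u_1-u_1^f\ge M/5$. Hence there is $C_1=C_1(\alpha)\ge1$ such that, on $E_1$,
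\begin{align}
(s,X_s)\in\BB_\tau:=\{\tau\le s\le1,\ s/10\le\xi\le C_1s,\ |y|\le Y\}\qquad\mbox{for all }\tau\le s\le1.\label{eq:box}
\end{align}

\subsection*{The shear smooths the solution tangentially}
In the new variables,
\[
\pa_s\theta+\beta\cdot\nabla\theta-\LL\theta=0,\qquad\beta=-\Big(\frac{u_1}M,\frac{u_2}h\Big),\qquad\LL=\big(-(h/M)^2\pa_\xi^2-\pa_y^2\big)^{\alpha/2},
\]
and $\beta$ is divergence free. For $Y\le N\le\mu^{-1/200}$ let
\[
\DD_N=\{N^{-1}<s<2,\ s/40<\xi<8C_1,\ |y|<N\}\subset\KK'.
\]
Put $c_a=2a/\pi$. By \eqref{eq:velocity} and \eqref{eq:ratio}, in $\DD_N$ we have
\begin{align}
\beta_1=\frac{c_a}M\log\frac{2M\xi}{h|y|}+\beta_1',\quad\beta_2=-\frac{c_ay}{M\xi}+\beta_2',\qquad\|\beta_1'\|_{L^M}\le\mu^{1/5},\quad\|\beta_2'\|_{L^M}\le Y,\label{eq:beta}
\end{align}
and $\|\beta_1\|_{L^M}\le C$. More precisely, with $\RSZ_1=\pa_{x_1}\Lambda^{-1}$,
\begin{align}
\beta_2'=-h^{-1}\RSZ_1(\sigma v)+O(\mu^{1/5})+o(1).\label{eq:beta2}
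\end{align}
The $L^M$ bounds can be used like uniform bounds, because H\"older's inequality gives
\begin{align}
\|gf\|_{L^2}\le\|g\|_{L^M}\|f\|_{L^2}^{1-2/M}\|f\|_{L^\infty}^{2/M}\le C\|g\|_{L^M}\big(\|f\|_{L^2}+\mu^3\|f\|_{L^\infty}\big).\label{eq:product}
\end{align}

Fix an even probability density $\eta\in C_c^\infty(-1,1)$ with $\hat\eta\ge0$, and write $\eta_d=d^{-1}\eta(\cdot/d)$. Let $P_N=P^\xi P^y$, where $P^\xi$ is convolution with $\eta_{N^{-37}}$ in $\xi$, and $P^y$ is convolution with $\eta_{N^{-4}}$ in $y$.

\begin{lemma}[\bf Transfer of regularity]\label{lem:hypo}
Let $f\in C_c^\infty(\DD_N)$ satisfy $\pa_sf+\beta\cdot\nabla f\pm\LL f=g$. Then
\[
\|f-P_Nf\|_{L^2}\le CA/N,\qquad\mbox{where }A=\|f\|_{L^2}+\|g\|_{L^2}+\mu^3\|f\|_{L^\infty}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:hypo}]
Let $\Pi=1-P^\xi$. Since $0\le P_N\le1$,
\[
\|f-P_Nf\|_{L^2}^2\le\langle(1-P^y)f,f\rangle+\langle P^y\Pi f,f\rangle.
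\]
The energy identity gives $\langle\LL f,f\rangle\le A^2$. So the first term is at most $CN^{-4\alpha}A^2\le CN^{-2}A^2$.

Write $f^y=f(\cdot,\cdot,y)$, and let $(\cdot,\cdot)$ be the inner product of $L^2(ds\,d\xi)$. The second term equals
\begin{align}
\iint\eta_{N^{-4}}(y-y')\,(f^y,\Pi f^{y'})\,dy\,dy'.\label{eq:double}
\end{align}
Let $\chi(y,y')$ be a cut-off which vanishes if one of the numbers $|y|$, $|y'|$, $\big||y|-|y'|\big|$ is less than $N^{-8}$, and equals $1$ on $[-N,N]^2$ if they all exceed $2N^{-8}$. We take it supported in $[-2N,2N]^2$, with $|\nabla\chi|\le CN^8$. By Schur's test, the part of \eqref{eq:double} which carries the factor $1-\chi$ is at most $CN^{-2}A^2$.

For the other part, we write the equation as
\[
\pa_sf+\pa_\xi\big((B(\xi)+U(y))f\big)=S:=\pa_\xi G_1+\pa_yG_2+G_0,\qquad U(y)=-\frac{c_a}M\log|y|.
\]
Here $B$ equals $(c_a/M)\log(2M\xi/h)$ on the support of $f$, and has Lipschitz constant at most $CN$. The symbol of $\LL$ at the frequency $(k,l)$ is at most $1+h|k|+|l|$. Hence \eqref{eq:beta} and \eqref{eq:product} allow us to take
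\[
\|G_1\|_{L^2}\le C\mu^{1/5}A,\qquad\|G_2\|_{L^2}+\|G_0\|_{L^2}\le CN^2A.
\]
The operator $\mathcal T=\pa_\xi^{-1}\Pi$ has norm at most $CN^{-37}$, and $\|[B,\Pi]\|\le CN^{-36}$. We integrate $\pa_s(f^y\,\mathcal Tf^{y'})$ in $s$ and $\xi$, and obtain the identity
\[
(U(y')-U(y))\,(f^y,\Pi f^{y'})=(f^y,[B,\Pi]f^{y'})+(S^y,\mathcal Tf^{y'})+(f^y,\mathcal TS^{y'}).
\]
On the support of $\chi$ we have $|U(y')-U(y)|\ge N^{-10}$. Therefore the kernel
\[
\frac{\eta_{N^{-4}}(y-y')\chi(y,y')}{U(y')-U(y)}
\]
and its gradient are bounded by $CN^{32}$, and their $L^2(dy\,dy')$ norms are at most $CN^{33}$. We integrate the identity against this kernel, moving $\pa_y$ and $\pa_{y'}$ onto the kernel and $\pa_\xi$ onto $\mathcal T$. This bounds the remaining part of \eqref{eq:double} by
\[
CN^{33}(N^{-35}+\mu^{1/5})A^2\le CN^{-2}A^2.\qedhere
\]
\end{proof}

We apply the lemma first to the law of the trajectories. Let $X'$ be defined like $X$, after deleting from $W$ the jumps of length greater than $hY$. On $E_1$ we have $X'_s=X_s$ for $s\le1$. The density $p$ of $X'$ solves
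\[
\pa_sp+\beta\cdot\nabla p+\LL'p=0,
\]
where $\LL'$ is $\LL$ without the long jumps. It is smooth for $s>s_0$, because the drift is smooth with bounded derivatives.

\begin{lemma}[\bf Spreading of trajectories]\label{lem:density}
We have $\|p\|_{L^2(\BB_\tau)}\le(\tau\zeta)^{-64}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:density}]
The law of $X'$ is that of $X$ conditioned on the absence of long jumps for $s\le2$. This event has probability at least $1/2$. So \eqref{eq:nash} gives the crude bound $p\le\mu^{-2}$ for $\tau/2\le s\le2$.

Let $N=\zeta^{-3}\tau^{-2}$ and $n=\lceil3/\kappa\rceil$. Choose cut-offs $\chi_0,\dots,\chi_n$ supported in $\DD_N\cap\{s\ge\tau/2,\ |y|\le CY\}$, with derivatives bounded by $C/\tau$. We require that $\chi_0=1$ on $\BB_\tau$, and that $\chi_{j+1}=1$ at every point which is within one jump of the support of $\chi_j$. The function $f=\chi_jp$ solves the equation of Lemma~\ref{lem:hypo} with
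\[
g=p\,(\pa_s+\beta\cdot\nabla)\chi_j+[\LL',\chi_j]p+(\LL-\LL')f.
\]
The operator $\LL-\LL'$ has norm at most $1$ on $L^2$. Since $\alpha<1$, the commutator has norm at most $C/\tau$. By \eqref{eq:beta} and \eqref{eq:product}, it follows that $A\le CY\tau^{-2}(1+\|\chi_{j+1}p\|_{L^2})$. As $p$ is a probability density at each time, we also have $\|P_Nf\|_{L^2}\le N^{21}$. Thus
\[
\|\chi_jp\|_{L^2}\le N^{21}+C\zeta\,(1+\|\chi_{j+1}p\|_{L^2}).
\]
We iterate this $n$ times and use the crude bound at the last step. The result is $\|\chi_0p\|_{L^2}\le CN^{21}$, which implies the claim.
\end{proof}

Next we apply Lemma~\ref{lem:hypo} to the solution itself. Let $Y\le N'\le N$, and let $\chi$ be a cut-off supported in $\DD_{N'}$, with derivatives bounded by $N'$. Put $f_0=(\theta-a)/\delta$ and $f=\chi f_0=\chi v/\delta$. Then $|f|\le1$, and
\[
g=f_0(\pa_s+\beta\cdot\nabla)\chi-[\LL,\chi]f_0.
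\]
The first term has $L^2$ norm at most $CN'^4$, by \eqref{eq:beta}. In the commutator, the part $v/\delta$ of $f_0$ is bounded by $1$. It contributes at most $CN'^2$, because $\|\chi(\cdot+e)-\chi\|_{L^2}\le CN'^{1/2}\min\{1,N'|e|\}$ for spatial shifts $e$. The rest of $f_0$ is $O(\delta^{-1})$, and lies at distance at least $c/N'$ from the support of $\chi$ in the $x$ variables. It contributes at most $C\mu\delta^{-1}N'\chi\le CN'\chi$ pointwise. Consequently,
\begin{align}
\|f-P_Nf\|_{L^2}\le CN'^4/N,\qquad f=\chi v/\delta.\label{eq:smoothv}
\end{align}

\begin{lemma}[\bf The normal velocity is negligible]\label{lem:normal}
Given $\tau$ and $q$, if $\kappa$ is small enough, then $\|\beta_2'\|_{L^2(\BB_\tau)}\le\zeta^q$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:normal}]
Let $N'\ge Y^2/\tau$. In \eqref{eq:smoothv} take $\chi$ even in $y$, and equal to $1$ for $\tau\le s\le1$, $s/20\le\xi\le2C_1s$, $|y|\le N'/2$.

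At each time, the support of $(1-\chi)v$ lies at distance at least $hN'/4$ from $\BB_\tau$ in the $x$ variables. On $\BB_\tau$, the function $\RSZ_1(\sigma(1-\chi)v)$ thus has an $x_2$ derivative of size at most $C\delta/(hN')$. It is odd in $x_2$, and so it is bounded there by $C\delta Y/N'$.

The symbol of $\RSZ_1$ at the frequency $(k,l)$ has modulus at most $h|k|(h^2k^2+l^2)^{-1/2}$. The integral of its square with respect to $l$ is at most $\pi h|k|$. For $G$ supported in $\{|y|\le2N'\}$, this implies
\[
\|\RSZ_1G\|_{L^2}^2\le ChN'\|\pa_\xi G\|_{L^2}\|G\|_{L^2}.
\]
We use this for $G=\sigma P_Nf$, and \eqref{eq:smoothv} for $\sigma(f-P_Nf)$. By \eqref{eq:beta2},
\[
\|\beta_2'\|_{L^2(\BB_\tau)}\le\frac{C\delta}h\Big(\frac{Y^{3/2}}{N'}+\frac{N'^4}N+\big(hN'^2N^{37}\big)^{1/2}\Big)+C\mu^{1/5}Y^{1/2}.
\]
In view of \eqref{eq:ratio}, it remains to choose first $N'$ and then $N$ as large powers of $\zeta^{-1}$, and finally $\kappa$ small.
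\end{proof}

\subsection*{A linear model}
The preceding lemmas will allow us to replace the drift by one which does not depend on time. The time derivative of a solution is then controlled by the maximum principle, and $\xi$ can play the role of time. The next lemma gives the resulting decay of oscillation.

\begin{lemma}[\bf H\"older estimate]\label{lem:holder}
There is an absolute constant $\gamma>0$ with the following property. Let $f$ be smooth on $[\xi_0,1]\times\RR$, where $\xi_0>0$, and suppose that
\[
|f|\le1,\qquad\big|b_1\pa_\xi f+b_2\pa_yf-|\pa_y|^\alpha f\big|\le E,\qquad\tfrac12\le b_1\le1,\qquad yb_2\le0,
\]
with $E\ge1$. Then, for $r\le1$, the oscillation of $f$ on $\{\xi_0\le\xi\le r^\alpha,\ |y|\le r\}$ is at most $CEr^\gamma$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:holder}]
All constants in this proof are absolute. Let $\gamma\le1/4$ and $\Omega(y,y')=R^\gamma$, where $R^2=\xi^{2/\alpha}+y^2+y'^2$. By scaling,
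\[
|\pa_\xi\Omega|+\big||\pa_y|^\alpha\Omega\big|+\big||\pa_{y'}|^\alpha\Omega\big|\le C\gamma R^{\gamma-\alpha}.
\]
We claim that $H=f(\xi,y)-f(\xi,y')-A\Omega(y,y')$ is negative if $\gamma$ is small and $A>2$ is a large multiple of $E$.

This is clear where $R\ge1$. If the claim fails, let $\xi<1$ be the largest value at which $H$ vanishes, at a point $(y,y')$ say. There $\pa_\xi H\le0$ and $\pa_yH=\pa_{y'}H=0$. Since $yb_2\le0$, the latter equalities show that $b_2\pa_yf\le0$ at $y$, and $b_2\pa_yf\ge0$ at $y'$.

The functions $d(z)=-H(\xi,z,y')$ and $d'(z)=-H(\xi,y,z)$ are non-negative, and vanish at $y$ and $y'$ respectively. For $|z|\ge R$,
\[
d(z)+d'(z)=A\big(\Omega(z,y')+\Omega(y,z)-\Omega(y,y')\big)\ge AR^\gamma.
\]
We use the differential inequality at $y$ and at $y'$, dividing by $b_1$ in each case. This gives
\[
\pa_\xi H\ge c\int_{|z|\ge R}\frac{d(z)+d'(z)}{|z|^{1+\alpha}}\,dz-C\gamma AR^{\gamma-\alpha}-4E\ge(c-C\gamma)AR^{\gamma-\alpha}-4E>0,
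\]
a contradiction.

In particular, $|f(r^\alpha,y)-f(r^\alpha,0)|\le A(r^2+y^2)^{\gamma/2}$. The function
\[
A(r^2+y^2)^{\gamma/2}+CAr^{\gamma-\alpha}(r^\alpha-\xi)
\]
is a supersolution in the direction of decreasing $\xi$. It therefore bounds $|f(\xi,y)-f(r^\alpha,0)|$ for $\xi\le r^\alpha$, and the lemma follows.
\end{proof}

Let $y_0<1$ be a power of $\zeta$. Choose smooth truncations $n(y)$ of $|y|$ and $m(y)$ of $y$ as follows. The function $n$ is even and positive, equals $|y|$ for $y_0\le|y|\le Y$, and is constant for $|y|\le y_0/2$ and for $|y|\ge2Y$. The function $m$ equals $y$ for $|y|\le Y$ and vanishes for $|y|\ge2Y$. We arrange that $ym\ge0$, and that $|yn'|/n$ and $|m'|$ are bounded by an absolute constant. The model operator is
\[
\GG=\pa_s+b_1\pa_\xi+b_2\pa_y-|\pa_y|^\alpha,\qquad b_1=\frac{c_a}M\log\frac{2M\xi}{h\,n(y)},\qquad b_2=-\frac{c_am(y)}{M\xi},
\]
for $\tau/20\le\xi\le4C_1$. In this range $1/2\le b_1\le1$. We extend the coefficients smoothly to all $\xi$, with bounded derivatives and the same bounds on $b_1$.

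\begin{lemma}[\bf Derivatives of the model solution]\label{lem:model}
Let $s_*\le1$, and let $\GG V=0$ for $0\le s\le s_*$. Suppose that $V(s_*)$ is smooth and supported in $\{1/100\le\xi\le3C_1,\ |y|\le3Y\}$, and put $E=Y(1+\|V(s_*)\|_{C^2})$. There is an absolute constant $C_2$ such that, for $\xi\ge\tau/20$,
\[
|\pa_sV|\le CE,\qquad|\pa_\xi V|\le CE\tau^{-C_2},\qquad|\pa_yV|\le CE\tau^{-C_2}y_0^{-1}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:model}]
Since $b_1>0$, the function $V$ vanishes for $\xi\ge3C_1$. Comparison with $\langle y\rangle^{-1-\alpha}$ shows that $V$ and its derivatives decay at this rate in $y$. This justifies the use of the maximum principle below. The first bound holds at $s=s_*$ by the equation, and it propagates because $\GG\pa_sV=0$.

Let $Z=\alpha s\pa_s+\alpha\xi\pa_\xi+y\pa_y$ be the scaling field of the dissipation. A direct computation gives
\begin{align*}
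\GG ZV&=-(Zb_1)\pa_\xi V-\big(Zb_2-(1-\alpha)b_2\big)\pa_yV,\\
\GG(\xi\pa_\xi V)&=(b_1-\xi\pa_\xi b_1)\pa_\xi V-\xi(\pa_\xi b_2)\pa_yV.
\end{align*}
Let $\mathcal N(\xi)=\sup_{s,y}(|\pa_sV|+|\xi\pa_\xi V|+|ZV|)$. Then $|y\pa_yV|\le\mathcal N$, so both right sides are bounded by an absolute multiple of $\mathcal N(\xi)/\xi$. Since $b_1\ge1/2$, the maximum principle gives
\[
\mathcal N(\xi)\le CE+C_3\int_\xi^{3C_1}\mathcal N(\xi')\frac{d\xi'}{\xi'}
\]
with $C_3$ absolute. Gr\"onwall's inequality yields the second bound. The third follows in the same way from
\[
|\GG\pa_yV|\le Cy_0^{-1}|\pa_\xi V|+C_3\xi^{-1}|\pa_yV|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step2}]
It remains to show that the values of $\theta$ at two points of the window \eqref{eq:window} differ by at most $C\mu\zeta^{-1/8}=C\delta\zeta$. We consider the trajectories issued from both points.

\emph{The terminal datum.} Let $\chi$ be a cut-off which equals $1$ on $\BB_{1/2}$ and is supported in
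\[
\{1/4\le s\le3/2,\ s/20\le\xi\le2C_1,\ |y|\le2Y\}.
\]
Put $f=\chi v/\delta$. By \eqref{eq:smoothv}, there is a power $N$ of $\zeta$ such that $\|f-P_Nf\|_{L^2}\le\zeta^{66}$. Lemma~\ref{lem:density}, used with $\tau=1/2$, gives $\int_{\BB_{1/2}}|f-P_Nf|\,p\le C\zeta^2$ for each of the two starting points. Hence there is a time $s_*\in[1/2,1]$ such that, for both of them,
\[
\EE\big[({\bf 1}_{\BB_{1/2}}|f-P_Nf|)(s_*,X'_{s_*})\big]\le\zeta.
\]
Let $V$ solve $\GG V=0$ with $V(s_*)=P_Nf(s_*)$. Then $|V|\le1$, and the number $E$ in Lemma~\ref{lem:model} is bounded by a power of $\zeta$ which does not depend on $\tau$ or $y_0$.

On $E_0$ the trajectory stays in $\KK$, where $|\theta-a|\le\delta$. Recall that $\PP(E_0)\ge1-C\mu$, $\PP(E_1)\ge1-\zeta$ and $\mu\le\delta\zeta$. The representation of $\theta$ at time $s_*$, together with \eqref{eq:box}, gives
\begin{align}
\theta(x,-s_0)=a+\delta\,\EE\big[{\bf 1}_{E_1}V(s_*,X'_{s_*})\big]+O(\delta\zeta).\label{eq:terminal}
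\end{align}

\emph{The parameters.} We make the following choices, in this order. First, $\tau$ is a power of $\zeta$ such that
\begin{align}
E\,(\tau Y)^\gamma\le\zeta.\label{eq:tau}
\end{align}
Put $E'=E\tau^{-C_2}(\tau\zeta)^{-64}$. Second, $y_0$ is a power of $\zeta$ such that $E'y_0^{1/2}\le\zeta$. Third, $q$ is such that $E'y_0^{-1}\zeta^q\le\zeta$. All the exponents involved are absolute. Last, we fix $\kappa$ so small that Lemma~\ref{lem:normal} holds for these $\tau$ and $q$, and that all the powers of $\zeta$ used above lie in $[\mu^{1/200},\mu^{-1/200}]$.

\emph{Comparison with the model.} On $\BB_\tau$ we have
\begin{align}
(\pa_s+\beta\cdot\nabla-\LL')V=(\beta_1-b_1)\pa_\xi V+\beta_2'\pa_yV-(\LL'-|\pa_y|^\alpha)V.\label{eq:defect}
\end{align}
By \eqref{eq:beta}, $\|\beta_1-b_1\|_{L^2(\BB_\tau)}\le Cy_0^{1/2}+C\mu^{1/5}Y^{1/2}$. Lemmas~\ref{lem:density}, \ref{lem:normal} and \ref{lem:model} then show that the absolute values of the first two terms, integrated against $p$ over $\BB_\tau$, are at most
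\[
CE'\big(y_0^{1/2}+\mu^{1/5}Y^{1/2}+y_0^{-1}\zeta^q\big)\le C\zeta.
\]
The last term is at most $ChY\|\pa_\xi V\|_{L^\infty}+CY^{-\alpha}\le C\zeta$. Indeed, the first summand is the cost of dropping the $\xi$ component of each jump, and the second is the cost of restoring the long jumps. A jump changes $\xi$ by at most $hY<\tau/20$, so only values of $V$ with $\xi\ge\tau/20$ are involved.

We apply It\^o's formula to $V(s,X'_s)$ between $\tau$ and $s_*$, stopping at the first exit from $\BB_\tau$. By \eqref{eq:box}, no exit occurs on $E_1$. Since $|V|\le1$ and $\PP(E_1)\ge1-\zeta$, the bounds for \eqref{eq:defect} give
\[
\EE\big[{\bf 1}_{E_1}V(s_*,X'_{s_*})\big]=\EE\big[{\bf 1}_{E_1}V(\tau,X'_\tau)\big]+O(\zeta).
\]

\emph{Conclusion.} On $E_1$, the point $X'_\tau$ lies in $\{\tau/10\le\xi\le C_1\tau,\ |y|\le\tau Y\}$, and $C_1\tau\le(\tau Y)^\alpha$. Since $|\pa_sV|\le CE$, Lemma~\ref{lem:holder} applies to $V(\tau,\cdot,\cdot)$ with $r=\tau Y$. By \eqref{eq:tau}, the oscillation of $V(\tau,\cdot,\cdot)$ on this set is at most $C\zeta$. Returning to \eqref{eq:terminal}, we find
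\[
\theta(x,-s_0)=a+\delta\,V(\tau,\tau,0)+O(\delta\zeta)
\]
at both starting points, with the same function $V$. The two values thus differ by at most $C\delta\zeta$. This completes the proof of Theorem~\ref{thm:step2}, and hence that of Theorem~\ref{thm:shock}.
\end{proof}

\end{document}
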